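\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}
\numberwithin{equation}{section}

\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\IMG}{{\rm IMG}}

\begin{document}

\title{Wild actions and the growth of iterated monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth of the iterated monodromy group of every real quadratic polynomial $z^2+c$, $c\ne0$, with periodic critical point. The growth is exponential if one of the renormalizations of the polynomial is a period doubling, and intermediate otherwise. In particular, the group of the airplane polynomial has intermediate growth. We also prove intermediate growth for every real non-renormalizable quadratic polynomial with strictly pre-periodic critical point, other than $z^2-2$.
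\end{abstract}

\maketitle

\section{Introduction}

This paper is about the word growth of iterated monodromy groups of real quadratic polynomials. The main theorem relates growth to renormalization. Its proof excludes polynomial growth by using that the action of such a group on the boundary of the tree is wild. We begin with the notions needed for the statement.

Let $f(z)=z^2+c$, put $c_j=f^j(0)$, and suppose that $P=\{c_j\mid j\ge1\}$ is finite. The fundamental group of $\mathbb C\setminus P$ acts on the binary tree of preimages of a base point. Its image is the \emph{iterated monodromy group} $\IMG(f)$, see \cite{Nekr}. A finitely generated group has \emph{intermediate growth} if the number of elements of length at most $N$ is $e^{o(N)}$ but is not bounded by a polynomial in $N$.

The groups of $z^2$ and $z^2-2$ are virtually cyclic. Grigorchuk and \.Zuk \cite{GZ} proved that the Basilica group $\IMG(z^2-1)$ has exponential growth. Bux and P\'erez \cite{BP} proved that $\IMG(z^2+i)$ has intermediate growth, and their method gave two more pre-periodic examples in \cite{DKS}. Two questions have remained open, see the discussions in \cite{HM,Nekr2011}. The first asks for the growth of the group of the \emph{airplane}, the real polynomial whose critical point has period $3$. The second is the conjecture that non-renormalizable quadratic polynomials with strictly pre-periodic critical point, other than $z^2-2$, have groups of intermediate growth. Hlushchanka and Meyer \cite{HM} showed that the analogous statement fails in higher degree.

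\medskip
We answer the first question and prove the conjecture for real parameters. Let $c$ be real, and let
$$1=p_0<p_1<\dots<p_m$$
be the renormalization periods of $f$. If $0$ is periodic, its period is included as $p_m$. The $k$-th renormalization straightens to a real quadratic polynomial $f_k$. If $0$ is periodic then $f_m=z^2$, and otherwise $f_m$ is non-renormalizable. We call step $k\ge1$ a \emph{period doubling} if $p_k=2p_{k-1}$.

\begin{thm}\label{thm-main}
Let $f(z)=z^2+c$ be real and post-critically finite, with $c\ne0,-2$.
\begin{enumerate}
\item If no step is a period doubling, then $\IMG(f)$ has intermediate growth.
\item If some step $k$ is a period doubling and $f_k\ne z^2-2$, then $\IMG(f)$ has exponential growth.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-periodic}
Let $c\neq0$ be real and let $0$ be periodic. Then $\IMG(f)$ has exponential growth if some step is a period doubling, and intermediate growth otherwise. In particular, the growth is intermediate whenever the period of $0$ is odd, as it is for the airplane.
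\end{cor}

\begin{cor}
Let $c\ne-2$ be real, let $0$ be strictly pre-periodic, and let $f$ be non-renormalizable. Then $\IMG(f)$ has intermediate growth.
\end{cor}

The groups in Corollary \ref{cor-periodic} are torsion free by \cite{BN}. To our knowledge, no hyperbolic polynomial was previously known to have a group of intermediate growth.

We do not treat non-real parameters, and Theorem \ref{thm-main} leaves out one family of real ones.

\begin{prob}
{\rm Find the growth of $\IMG(f)$ when step $m$ is the only period doubling and $f_m=z^2-2$.}
\end{prob}

To exclude polynomial growth we use Lukina's study \cite{Lukina} of the following property.

\begin{defn}
An action on a Cantor set is \emph{\bf locally quasi-analytic} if there is $\epsilon>0$ such that, for every open set $U$ of diameter less than $\epsilon$, an element which is the identity on a non-empty open subset of $U$ is the identity on $U$.
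\end{defn}

Lukina proved that for $c\ne0,-2$ the closure of $\IMG(f)$ does not act in this way on the boundary of the tree, that is, the action is \emph{wild}. She did so by exhibiting elements which are trivial on one cylinder but not on a neighboring one. In the periodic case these come from the $2^r$-th powers of the generator at the critical value. In the pre-periodic case they are the generators at the periodic points of $P$.

The upper bound on growth rests on cancellation, where similar elements appear. A subword which is trivial on a cylinder is erased from the corresponding section. A long word whose sections do not become shorter must therefore avoid such subwords at every level, and this determines the word almost completely. Loops around the critical value lead to congruences modulo every power of $2$ (Proposition \ref{prop-weights}). Loops around periodic points lead to linear relations between distant letters (Proposition \ref{prop-signs}).

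Bounding growth through the lengths of sections goes back to Grigorchuk \cite{Gri}. The reduction to incompressible words appears in \cite{BP,BaPo,Fr}, and lengths of sections are measured by traverses in \cite{Nekr2018,BNZ,MNZ}. The mechanism behind statement (2), a Basilica recursion inside a renormalizable polynomial, is known, see \cite{Nekr2011,HM}; we include the short proof. The new part is statement (1).

Section \ref{sec-words} encodes paths by words. Section \ref{sec-renorm} recalls renormalization and proves statement (2). Section \ref{sec-cancel} finds a range of levels with little cancellation, and Section \ref{sec-visits} describes the words at those levels. We count these words and finish the proof in Section \ref{sec-growth}.

\section{Iterated monodromy groups and words}\label{sec-words}

From now on $f$ is as in Theorem \ref{thm-main}, so $-2<c\le-1$. The interval $H=[c_1,c_2]$ contains $P$, and $f(H)=H$ and $f^{-1}(H)=[c_1,-c_1]$. The components of $H\setminus P$ are called \emph{edges}. We choose a base point in each edge.

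Let $\cO$ be the plane with the points of $P$ removed if $0$ is periodic, and made into cone points of order $2$ otherwise. Homotopies are taken in $\cO$. Homotopic paths have homotopic lifts by $f$, and $\IMG(f)$ is a quotient of $\pi_1(\cO)$.

\subsection{Words}
A \emph{turn} $(q,w)$, with $q\in P$, arrives at $q$ along an edge, goes around $q$ through the angle $\pi w$, and leaves along an edge. The \emph{winding} $w$ lies in $\mZ$ in the periodic case and in $\mZ/4\mZ$ in the pre-periodic case. A turn with odd winding is a \emph{pass}. At $c_1$ and $c_2$ all windings are even.

A \emph{word} $e_0t_1e_1\cdots t_\ell e_\ell$ is a path between base points, made of edges $e_i$ and turns $t_i$. It is \emph{reduced} if no winding is zero and consecutive turns are at different points. In a reduced word each of $e_1,\dots,e_{\ell-1}$ is \emph{traversed} from end to end.

The group $\pi_1(\cO)$ is the fundamental group of a segment of cyclic groups. So every path between base points is homotopic to a unique reduced word. One finds it by repeatedly \emph{cancelling} two consecutive crossings of a point $x\in H\setminus P$ which bound a null-homotopic loop, and by adding the windings of consecutive turns at the same point. We fix an order for these operations. The surviving crossings of $x$ correspond to the traverses of its edge, up to a bounded error at the ends of the path. No homotopic path has fewer crossings. All this applies also to paths along the tree $f^{-r}(H)$, which retracts onto $H$.

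\subsection{Lifting}
A word has two lifts by $f$, which are exchanged by $z\mapsto-z$. A turn $(q,w)$ with $q\ne c_1$ lifts to turns of winding $w$ at the two preimages of $q$. A turn $(c_1,w)$ lifts to two turns $(0,w/2)$. We say that a subword \emph{swaps} if the sum of its windings at $c_1$ is $2$ modulo $4$. This is the condition for the two lifts to exchange sides of $0$.

Join the ends of the two lifts to base points by fixed paths, and reduce. The resulting words are the \emph{children} of the given word. For a loop $\gamma$, let $\Gamma^j$ be the indexed family of its $2^j$ descendants in generation $j$. These represent the sections of $\gamma$ at level $j$. By the wreath recursion, the image of $\gamma$ in $\IMG(f)$ is determined by $\Gamma^j$ together with $O(2^j)$ bits, which record swaps and end edges in the earlier generations.

\section{Renormalization}\label{sec-renorm}

For $0\le k\le m$ and $i\in\mZ/p_k\mZ$, let $J^k_i$ be the convex hull of $\{c_j\mid j\ge1,\ j\equiv i \bmod p_k\}$. We use the following standard facts, see \cite{MS,MT}.

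\begin{enumerate}
\item[(R1)] For $1\le i\le p_k$ the endpoints of $J^k_i$ are $c_i$ and $c_{i+p_k}$. We have $0\in J^k_0$ and $f(J^k_i)=J^k_{i+1}$. For fixed $k$ these intervals are pairwise disjoint, unless step $k$ is a period doubling and $f_k=z^2-2$. The map $f^{p_k}$ on $J^k_0$ is conjugate to $f_k$ on $[f_k(0),f_k^2(0)]$.
\item[(R2)] Let $g\ne z^2$ be a real post-critically finite quadratic polynomial with no renormalization of period $2$, and let $\alpha$ be its negative fixed point. Then $-\alpha<g^2(0)$. On $[g(0),g^2(0)]$ the map $g$ is monotonically semiconjugate to the core of a tent map of slope greater than $\sqrt2$. The semiconjugacy sends the intervals of the first renormalization to distinct points, and is a conjugacy if $g$ is non-renormalizable. Under such a tent map, every non-degenerate interval has an iterate equal to the core.
\end{enumerate}

\subsection{Period doubling}

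\begin{prop}\label{prop-exp}
If step $k$ is a period doubling and $f_k\ne z^2-2$, then a subgroup of $\IMG(f)$ maps onto $\IMG(z^2-1)$.
\end{prop}

\begin{proof}
Put $p=p_{k-1}$. The intervals $J^k_i$ and $J^k_{i+p}$ are separated by a point $\alpha_i$, $i\in\mZ/p\mZ$, with $f(\alpha_i)=\alpha_{i+1}$. For $i\in\mZ/2p\mZ$, let $\tau_i$ be the loop which goes from $\alpha_i$ along the real line to $J^k_i$, circles it once counterclockwise, and returns.

If $i\ne1$, the lift of $\tau_i$ at $\alpha_{i-1}$ is $\tau_{i-1}$. The other lift is a loop enclosing no point of $P$. The two lifts of $\tau_1$ join $\alpha_0$ and $-\alpha_0$, and their product is $\tau_0$.

Put $a=\tau_1$ and $b=\tau_{1+p}$, and connect $\alpha_0$ to $-\alpha_0$ by the lift of $a$. Then $a$ swaps and has sections $1$ and $\tau_0$, while $b$ does not swap and has sections $\tau_p$ and $1$. Lifting $p-1$ more times along the orbit of $\alpha_1$ takes $\tau_0$ to $b$ and $\tau_p$ to $a$. This recursion does not depend on $f$, and for $f=z^2-1$ it defines the Basilica group.

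If a word in $a,b$ is trivial in $\IMG(f)$, then it does not swap, and its two sections under this recursion are trivial in $\IMG(f)$. By induction on the level, it is trivial in the Basilica group.
\end{proof}

\subsection{Clusters}
From here until Section \ref{subsec-proof} we assume that no step is a period doubling, so $p_k\ge3p_{k-1}$.

The intervals $J^k_i$ are the \emph{$k$-clusters}. In the periodic case put $M=m$. In the pre-periodic case put $M=m+1$ and call the points of $P$ the $M$-clusters. In both cases the $M$-clusters are the points of $P$.

An edge has \emph{depth} $k$ if it lies in a $k$-cluster but not in a $(k+1)$-cluster. The union of the $k$-clusters is forward invariant, so depth does not decrease along an orbit which avoids $P$. Write $e\to e'$ if $e,e'$ are edges with $f(e)\supset e'$.

\begin{lemma}\label{lemma-connected}
The edges of a given depth $k$ span a strongly connected graph under the relation $\to$.
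\end{lemma}

\begin{proof}
Some iterate of an edge $e$ of depth $k$ contains an edge of depth $k$ in $J^k_0$. Apply (R2) to $f_k$. This edge has non-degenerate image in the tent model. So a further iterate of $e$ contains all edges of depth $k$ in $J^k_0$. Since $f(J_i^k)=J_{i+1}^k$, the subsequent iterates contain those in the other $k$-clusters. The connecting orbits stay at depth $k$ because depth does not decrease.
\end{proof}

\section{Cancellation}\label{sec-cancel}

Fix a finite generating set of $\pi_1(\cO)$. Let $B_N$ be the set of reduced loops representing elements of length at most $N$, and put $L=\lfloor\log\log N\rfloor$. All estimates below are uniform in $\gamma\in B_N$. Note that $2^{L^2}=N^{o(1)}$.

Let $n_e(\Gamma)$ be the number of traverses of $e$ in a family $\Gamma$. Each crossing of $f(x)$ by a word gives exactly one crossing of $x$ by one of its lifts. Hence
\begin{equation}\label{eq-nonexp}
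n_e(\Gamma^{j+1})\le n_{e'}(\Gamma^j)+O(2^j)\qquad\text{if } e\to e'.
\end{equation}
So for $j\le L^2$ the family $\Gamma^j$ has $O(N)$ turns. In the periodic case the sum of the absolute values of the windings is also $O(N)$. Indeed, a turn $(q,w)$ has either one lift at a point of $P$, of winding $w$, or two lifts of winding $w/2$.

\begin{lemma}\label{lemma-window}
For every $\gamma\in B_N$ there is $j\le L^2-L$ such that the families $\Gamma_s=\Gamma^{j+s}$ satisfy
$$n_e(\Gamma_{s+1})=n_{e'}(\Gamma_s)+o(N)$$
for all $0\le s<L$ and all arrows $e\to e'$ between edges of equal depth.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-connected}, at each depth there is a closed walk using every arrow. Let $\Phi(j)$ be the sum of $n_e(\Gamma^j)$ over the edges $e$ on these walks, with multiplicity. Then $\Phi(j)-\Phi(j+1)$ is the sum of the terms $n_{e'}(\Gamma^j)-n_e(\Gamma^{j+1})$ over their arrows. Each term is at least $-O(2^j)$ by \eqref{eq-nonexp}. Since $0\le\Phi=O(N)$, on one of $L$ consecutive blocks of $L$ levels the total decrease of $\Phi$ is $O(N/L)$. Take $j$ to be the start of this block.
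\end{proof}

We fix such a $j$ for each $\gamma$. In what follows $N\to\infty$, while $s$ and all other parameters are fixed.

\begin{defn}
A set associated with $\gamma$ is \emph{\bf rare} if it has $o(N)$ elements. Data associated with $\gamma$ are \emph{\bf cheap} if they take $e^{o(N)}$ values as $\gamma$ ranges over $B_N$.
\end{defn}

Consider a choice of at most $\epsilon N$ among $O(N)$ positions, carrying integer labels of total absolute value $O(N)$. For small $\epsilon$ the number of such choices is at most
\begin{equation}\label{eq-count}
\exp\bigl(O(\epsilon\log(1/\epsilon))\,N\bigr).
\end{equation}
In particular, rare labelled sets of this kind are cheap. So are $O(\log N)$ bits for each word of $\Gamma_s$, and we will record the ends of words without further comment. Our goal is to show that $\Gamma_s$ is cheap for some $s$.

\begin{lemma}\label{lemma-cancel}
Suppose $x$ and $f^r(x)$ lie in edges of equal depth. Among the crossings of $x$ by the $f^r$-lifts of the words of $\Gamma_s$, the cancelled ones are rare. Pairs of consecutive crossings of $x$ which bound a null-homotopic loop are also rare.
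\end{lemma}

\begin{proof}
Let $x\in e$ and $f^r(x)\in e'$. Up to $N^{o(1)}$, there are $n_{e'}(\Gamma_s)$ crossings, and $n_e(\Gamma_{s+r})$ of them survive. The intermediate iterates of $x$ have the same depth, so the difference is $o(N)$ by Lemma \ref{lemma-window}. Given $K$ pairs as in the statement, at least $K/2$ of them are disjoint. Removing these lowers the number of crossings by at least $K$, so $K=o(N)$.
\end{proof}

A subword with a null-homotopic lift at $x$ acts trivially on the cylinder below $x$. Thus Lemma \ref{lemma-cancel} says that $\Gamma_s$ rarely contains the locally trivial elements discussed in the Introduction.

\section{Visits to clusters}\label{sec-visits}

Let $0\le k\le M$. The traverses of edges of depth less than $k$ cut a reduced word into \emph{$k$-visits}, each of which stays in one $k$-cluster. An $M$-visit is a turn. The \emph{$k$-shape} $S_k(\Gamma)$ records the sequence of these traverses in each word of $\Gamma$.

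For $k\ge1$, a $k$-cluster is \emph{inner} if it contains no endpoint of the $(k-1)$-cluster around it. A \emph{reversal} is a $k$-visit to an inner cluster which is preceded and followed by the same edge.

\subsection{Reversals and swaps}

\begin{lemma}\label{lemma-reversal}
For $1\le k\le M$, reversals among the $k$-visits of $\Gamma_s$ are rare.
\end{lemma}

\begin{proof}
Let $Q\subset J^{k-1}_i$ be an inner $k$-cluster. We first find an interval $Q'$ inside an edge of depth $k-1$, and $r\geq1$, such that $f^r$ maps a neighborhood of $Q'$ homeomorphically onto a neighborhood of $Q$, with $f^r(Q')=Q$.

Take the preimage of $Q$ in $J^{k-1}_{i-1}$. If $J^{k-1}_{i-1}$ contains $0$, take the preimage between $c_{p_{k-1}}$ and $0$; this segment maps homeomorphically onto $J^{k-1}_1$. The preimage either is an inner $k$-cluster or lies in an edge of depth $k-1$. In the first case we repeat the construction.

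If this never stops, $Q$ belongs to a cycle of inner clusters. For $k\le m$ this is impossible, since the $k$-clusters form a single cycle and $J^k_1$ is not inner. For $k=m+1$ we get a cycle of $f_m=z^2+c'$ in $(c',0)$, where $f_m$ is decreasing. Its period is at most $2$. The two points of period $2$ have product $c'+1<0$, so the cycle is the fixed point $\alpha$. In this case take the preimage $-\alpha$ once. It is an interior point by (R2), and it is not periodic, so the construction then stops.

Now a reversal at $Q$ has an $f^r$-lift which crosses a point just outside $Q'$, stays in the edge containing $Q'$, and crosses back. The claim follows from Lemma \ref{lemma-cancel}.
\end{proof}

\begin{lemma}\label{lemma-swap}
For $1\le k\le M$, all but a rare set of the $k$-visits of $\Gamma_s$ to the cluster containing $c_1$ swap.
\end{lemma}

\begin{proof}
If $k=m+1$, every turn at $c_1$ has winding $2$. Let $k\le m$. The endpoints of $J_0^{k-1}$ lie in the $k$-clusters with indices $p_{k-1}$ and $2p_{k-1}$. Since $p_k\ge3p_{k-1}$, the cluster $J_0^k$ is inner.

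The interval $f^{-1}(J^k_1)$ contains $J^k_0$ and meets no other $k$-cluster. Take $x$ just outside it. Then $x$ and $f(x)$ lie in edges of depth $k-1$. A visit which does not swap has a lift which enters and leaves through $x$. Either one of these two crossings is cancelled, or they bound a reversal at $J_0^k$ in $\Gamma_{s+1}$. Both events are rare, by Lemmas \ref{lemma-cancel} and \ref{lemma-reversal}.
\end{proof}

\subsection{Weights}
Let $u$ be a $k$-visit, $1\le k\le M$. If $k=M$, its \emph{weight} $W(u)$ is its winding, and we call $u$ regular. If $k<M$, its weight is the number of its traverses of a chosen edge of depth $k$ in its cluster. In this case $u$ is \emph{regular} if it is not at an end of its word, none of its $(k+1)$-visits is a reversal, and all its $(k+1)$-visits to the cluster of $c_1$ swap. Irregular visits are rare by Lemmas \ref{lemma-reversal} and \ref{lemma-swap}.

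For $k<M$, a regular visit runs exactly $W(u)$ times between the two end $(k+1)$-clusters of its $k$-cluster. A regular visit to $J^k_1$ enters and leaves on the right, so it makes $W(u)/2$ swapping visits at the left end. Therefore Lemma \ref{lemma-swap} gives, for all $1\le k\le M$,
\begin{equation}\label{eq-odd}
W(u)\equiv2\pmod4
\end{equation}
for all but a rare set of $k$-visits $u$ to the cluster of $c_1$.

\subsection{Following visits to the next level}
By Lemma \ref{lemma-connected}, each edge $e$ contains a point $x_e$ whose image lies in an edge of the same depth. We use crossings of these points to detect traverses.

Let $u'$ be a $k$-visit of $\Gamma_{s+1}$ to a cluster $Q'$. Let $Q$ be the $k$-cluster containing $f(Q')$, and let $\widetilde Q$ be the component of $f^{-1}(Q)$ containing $Q'$. The visit $u'$ comes from the part of a lift between two consecutive surviving crossings of points $x_e$ of depth less than $k$. The \emph{list} $A(u')$ consists, in order of time, of the visits to $Q$ whose lifts belong to this part and lie in $\widetilde Q$. A visit belongs to at most one list in each of the two children of its word.

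\begin{lemma}\label{lemma-lists}
Let $1\le k\le M$. If $S_k(\Gamma_s)$ is cheap, then so are $S_k(\Gamma_{s+1})$ and the lists $A(u')$. For all but a rare set of $u'$,
\begin{equation}\label{eq-add}
W(u')=\begin{cases}\ \sum_{u\in A(u')}W(u)&\text{if }0\notin Q',\\[2pt]
\ \frac12\sum_{u\in A(u')}W(u)&\text{if }0\in Q'.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
A lift crosses $x_e$ exactly when the word crosses $f(x_e)$ and the lift is on the same side of $0$ as $x_e$. Lifts change sides only during visits to the cluster of $c_1$. So $S_k(\Gamma_s)$, together with the rare set in Lemma \ref{lemma-swap}, determines for each lift its sequence of crossings of depth less than $k$. It also determines the positions of the lifted visits in that sequence. The cancelled crossings are rare by Lemma \ref{lemma-cancel}. Specifying them determines $S_k(\Gamma_{s+1})$ and the lists.

Discard those $u'$ which lie at an end of a word, whose part of the lift contains a cancelled crossing of some $x_e$, or whose list contains an irregular visit. They form a rare set. For the other $u'$ and $k=M$, formula \eqref{eq-add} is the addition of windings.

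Let $k<M$, and let $e$ be the edge chosen to define $W(u')$. Each $u\in A(u')$ crosses $f(x_e)$ exactly $W(u)$ times. If $0\notin Q'$, its lift in $\widetilde Q=Q'$ crosses $x_e$ equally often. If $0\in Q'$, each of the $W(u)/2$ round trips of $u$ swaps. It therefore carries each lift once from one end of $\widetilde Q$ to the other, crossing $x_e$ once.
\end{proof}

\begin{lemma}\label{lemma-last}
Let $e'$ be an edge adjacent to $Q'$. Suppose that $f$ maps the points of $e'$ just outside $\widetilde Q$ into an edge $e$ of the same depth as $e'$. Then all but a rare set of the visits to $Q$ which are followed by $e$ are last in the list of a visit to $Q'$ followed by $e'$. The same holds with ``preceded'' and ``first''.
\end{lemma}

\begin{proof}
Let $x\in e'$ be just outside $\widetilde Q$. One lift of such a visit leaves $\widetilde Q$ and at once crosses $x$. By Lemma \ref{lemma-cancel} it rarely returns to $x$ without reaching the far end of $e'$. By the same lemma, its crossing of $x_{e'}$ is rarely cancelled. In all other cases the conclusion holds. Reverse time for the second statement.
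\end{proof}

Substituting lists into lists attaches to each $k$-visit $v$ of $\Gamma_{s+n}$ a list $A^n(v)$ of visits of $\Gamma_s$. Its members are distinct, belong to one word, and are ordered by time. A visit lies in at most $2^n$ such lists. So a rare set of exceptions at an intermediate level affects only a rare set of $v$.

\section{Subexponential growth}\label{sec-growth}

\subsection{Congruences and the periodic case}

\begin{prop}\label{prop-weights}
Let $1\le k\le m$, and suppose that $S_k(\Gamma_{s_0})$ is cheap. Then for $s\ge s_0+p_k$ the weights of the $k$-visits of $\Gamma_s$ are cheap.
\end{prop}

\begin{proof}
Write $p=p_k$ and $Q_i=J^k_i$. Fix $s\ge s_0$ and $r\ge1$. We first treat visits to $Q_1$.

By Lemma \ref{lemma-lists}, the lists $A^{pr}(v)$ of the visits $v$ to $Q_1$ in $\Gamma_{s+pr}$ are cheap. They consist of visits to $Q_1$. The factor $\frac12$ in \eqref{eq-add} occurs once in every $p$ steps. Together with \eqref{eq-odd}, this gives
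\begin{equation}\label{eq-congruence}
\sum_{u\in A^{pr}(v)}W(u)=2^rW(v)\equiv2^{r+1}\pmod{2^{r+2}}
\end{equation}
outside a rare set of $v$.

We claim that all but a rare set of the visits to $Q_1$ in $\Gamma_s$ are last in such a list. Take $x$ just to the right of $Q_1$, and let $e_i$ be the edge containing $f^{i-1}(x)$, for $1\le i\le p$. The map $f^{i-1}$ is a homeomorphism near $Q_1$, so $e_i$ is adjacent to $Q_i$ and has depth $k-1$. The points of $e_p$ just outside $f^{-1}(Q_1)$ map into $e_1$.

Every visit to $Q_1$, except at the end of a word, is followed by $e_1$. Apply Lemma \ref{lemma-last} with $Q'=Q_p,Q_{p-1},\dots,Q_1$ and $e'=e_p,e_{p-1},\dots,e_1$ in turn, and repeat this $r$ times. A list has only one last member, so the exceptions at each step account for a rare set of the original visits. This proves the claim.

Now recover the weights of the visits to $Q_1$ in order of time. Outside a rare set, \eqref{eq-congruence} determines $W(u)$ modulo $2^{r+2}$ from the earlier weights. This determines $W(u)$ unless $|W(u)|\ge2^{r+1}$, which happens for $O(2^{-r}N)$ visits. Record the positions and weights of all these exceptions. By \eqref{eq-count}, the sequence of weights has at most
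$$\exp\bigl(O(r2^{-r})N+o(N)\bigr)$$
possible values. The constant in $O(\cdot)$ does not depend on $r$, and $r$ is arbitrary. So the weights at $Q_1$ are cheap for every $s\ge s_0$.

Finally, \eqref{eq-add} expresses the weights at $Q_i$ in $\Gamma_{s+1}$ through those at $Q_{i+1}$ in $\Gamma_s$, apart from a rare set which we record. After at most $p$ steps this reaches every cluster.
\end{proof}

\begin{prop}\label{prop-shape}
For all sufficiently large $s$, the shape $S_M(\Gamma_s)$ is cheap. If $0$ is periodic, then $\Gamma_s$ itself is cheap for all sufficiently large $s$.
\end{prop}

\begin{proof}
We show by induction on $k$ that $S_k(\Gamma_s)$ is cheap for large $s$. The shape $S_0$ carries no information. Let $k<M$.

Inside a $k$-visit, the path turns back at the two end $(k+1)$-clusters and keeps its direction at the inner ones, except at reversals. So its traverses of depth $k$ are determined by the first one, their number, and the positions of the reversals. Reversals are rare. The first traverse is determined by $S_k$, except at the start of a word.

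For $k=0$ and for irregular visits we record the number of traverses, which is cheap. For a regular visit, this number is $W(u)$ times the number of edges of depth $k$ in the cluster. These weights are cheap for large $s$ by Proposition \ref{prop-weights}. Hence $S_{k+1}(\Gamma_s)$ is cheap for large $s$.

If $0$ is periodic then $M=m$, and Proposition \ref{prop-weights} with $k=m$ also gives all the windings.
\end{proof}

\subsection{Strictly pre-periodic case}

\begin{prop}\label{prop-signs}
If $0$ is strictly pre-periodic, then $\Gamma_s$ is cheap for all sufficiently large $s$.
\end{prop}

\begin{proof}
Take $s$ so large that $S_M(\Gamma_s)$ is cheap. The shape determines which turns are passes, and all other turns have winding $2$. It remains to find the sign $w=\pm1$ of each pass. Fix a periodic point $q\in P$. There are infinitely many $n$ with $c_{n+1}=q$, and we consider only these.

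\emph{Pairing the passes.} By Lemma \ref{lemma-lists} with $k=M$, the lists $A^n(v)$ of the turns $v$ at $c_1$ in $\Gamma_{s+n}$ are cheap. They consist of turns at $q$. Outside a rare set of $v$,
\begin{equation}\label{eq-parity}
\sum_{u\in A^n(v)}W(u)=2\quad\text{in }\mZ/4\mZ .
\end{equation}

Take $x$ just to the right of $c_1$. For $0\le i\le n$ the point $f^i(x)$ lies in an edge $e_i$ adjacent to $c_{i+1}$. All these edges have depth $m$. Every pass at $q$ is preceded or followed by $e_n$. By $n$ applications of Lemma \ref{lemma-last}, all but a rare set of the passes at $q$ are first or last in some $A^n(v)$.

Discard the rare lists which contain one of the exceptional passes or violate \eqref{eq-parity}. Each remaining list contains at most two passes, and hence none or two by \eqref{eq-parity}. Call two passes in the same remaining list \emph{$n$-partners}. All but a rare set of passes at $q$ have an $n$-partner, and this pairing is cheap. By \eqref{eq-parity}, the sign of a pass and the length of its list determine the sign of its partner.

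\emph{Distances between partners.} Measure the distance between two turns of a word by the number of edges between them. For fixed $n$, the lists of the turns of one word of $\Gamma_{s+n}$ occupy disjoint intervals of time. So the distances between $n$-partners have sum $O(2^nN)$. Consequently, only $O(2^nN/D)$ pairs are at distance greater than $D$.

In the other direction, we claim that for each $D$ and all large $n$, the $n$-partners at distance at most $D$ are rare. Points close to a periodic point of $P$ keep their depth under $f$. Indeed, depth does not decrease, and the sides of the periodic points are permuted periodically. By both parts of Lemma \ref{lemma-last}, all but a rare set of turns at periodic points are therefore the only member of the list of a turn at the periodic preimage.

Fix $l$, and take $n$ so large that $c_{n+1-l}$ is periodic. Apart from rare cases, two $n$-partners then give rise to two different turns of a single reduced word of $\Gamma_{s+l}$. So an $f^l$-lift of the subword between the partners contains a whole edge of $H$.

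The map $f$ is subhyperbolic and $H$ lies in its Julia set. Hence the diameters of the components of $f^{-l}(H\setminus P)$ tend to zero uniformly as $l\to\infty$, see \cite[Section 19]{Milnor}. For large $l$, no lift of a path with at most $D$ edges contains a whole edge. This proves the claim.

\emph{Counting signs.} Let $\epsilon>0$ and $R\ge1$. Use the two distance estimates alternately to choose $D_0=0,n_1,D_1,\dots,n_R,D_R$ such that, for all but $\epsilon N+o(N)$ passes at $q$, the $n_i$-partner exists and is at a distance in $(D_{i-1},D_i]$ for every $i$. Such a pass has $R$ distinct partners.

The graph joining passes to their partners therefore has at most
$$O(N/R)+\epsilon N+o(N)$$
components. Given the cheap data above, one sign in each component determines all the signs. Since $R$ and $\epsilon$ are arbitrary, the signs at $q$ are cheap.

This holds at every periodic point of $P$ and for all large $s$. Finally, \eqref{eq-add} expresses the windings at $c_i$ in $\Gamma_{s+1}$ through those at $c_{i+1}$ in $\Gamma_s$, apart from a rare set. After at most $\#P$ further steps all windings are cheap.
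\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}\label{subsec-proof}

Statement (2) follows from Proposition \ref{prop-exp}, since the Basilica group has exponential growth \cite{GZ}.

For statement (1), choose $s$ such that $\Gamma_s$ is cheap, by Proposition \ref{prop-shape} or \ref{prop-signs}. The image of $\gamma\in B_N$ in $\IMG(f)$ is determined by $\Gamma_s$ and $N^{o(1)}$ further bits. Hence the ball of radius $N$ has $e^{o(N)}$ elements.

It remains to exclude polynomial growth. By \cite[Theorem 1.5]{Lukina}, for $c\ne0,-2$ the closure $\overline G$ of $\IMG(f)$ does not act locally quasi-analytically on the boundary of the tree. The action is transitive and isometric. So there is a decreasing sequence of open sets whose pointwise stabilizers form a strictly increasing chain of closed subgroups of $\overline G$.

If $\IMG(f)$ had polynomial growth, it would be virtually nilpotent by Gromov's theorem \cite{Gromov}. Then $\overline G$ would be a finitely generated virtually nilpotent pro-$2$ group. Every closed subgroup of such a group is finitely generated, and so its increasing chains of closed subgroups stabilize. This contradiction completes the proof. \qed

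\end{document}
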